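\documentclass[leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{subsubsection}{section}
\renewcommand{\thesubsubsection}{\thesection.\arabic{subsubsection}}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{maincor}{Corollary}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{fact}[subsubsection]{Fact}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Br}{Bar}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\sk}{sk}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Op}{\mathcal{O}}
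\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\BOp}{\mathsf{B}}
\newcommand{\COp}{\mathsf{C}}
\newcommand{\DOp}{\mathsf{D}}
\newcommand{\EOp}{\mathsf{E}}
\newcommand{\LOp}{\mathsf{L}}
\newcommand{\POp}{\mathsf{P}}
\newcommand{\Ser}{\mathsf{Ser}}

\title[Formal group laws and operadic mapping spaces]{Formal group laws and mapping spaces\\of differential graded operads\\with a suspended commutative operad as target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\POp_n$ be a cofibrant $E_n$-operad in differential graded modules over a commutative ring. Fresse proved that the space of maps from $\POp_n$ to the commutative operad $\COp$ is equivalent to the ground ring, viewed as a discrete set. We replace $\COp$ by its operadic suspensions $\Lambda^{-m}\COp$, $m\in\ZZ$.

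For $m=1$ and $n\geq 2$, we prove that the mapping space is the nerve of the groupoid of formal group laws and strict isomorphisms, over any ring. This nerve is a retract of the mapping space whenever $1\leq m<n$, and we decide exactly when the retraction is an equivalence. We also compute all homotopy groups when $m<0$, when $m\geq n$, and, for all $m$ and $n$, over $\QQ$-algebras. Finally, in every positive characteristic, we construct $E_\infty$-algebras with the cohomology of a sphere which are not determined by their formal group.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a commutative ring $\kk\neq 0$. Let $\Op_0$ be the model category of operads in differential graded $\kk$-modules (dg-modules) with no term of arity zero. The main theorem of Fresse's paper~\cite{FresseMapping} concerns the space of maps from a cofibrant $E_n$-operad $\POp_n$ to the commutative operad $\COp$. It states that the components of this space are contractible and are indexed by $\kk$.

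The operad $\COp$ is the endomorphism operad of the dg-module $\kk$. If we move this module to degree $-m$, then we get the operadic desuspension $\Lambda^{-m}\COp$. We extend Fresse's theorem to the family
\begin{equation*}
X_{n,m} = \Map_{\Op_0}(\POp_n,\Lambda^{-m}\COp),\qquad 1\leq n\leq\infty,\quad m\in\ZZ,
\end{equation*}
of which it is the case $m=0$. For $m>0$, the space $X_{n,m}$ classifies the augmented $E_n$-algebra structures on the cohomology of the $m$-sphere.

\medskip
By a formal group law, we mean a series $F\in\kk[[x,y]]$ such that $F(x,0) = F(0,x) = x$ and $F(F(x,y),z) = F(x,F(y,z))$. A strict isomorphism $F\rightarrow F'$ is a series $f(x) = x+a_2x^2+\cdots$ such that $f(F(x,y)) = F'(f(x),f(y))$. Let $\G_1(\kk)$ be the resulting groupoid. For $2\leq j\leq\infty$, let $\G_j(\kk)$ be the full subgroupoid of commutative laws. Let $\G_0(\kk)$ be the group of all series $x+a_2x^2+\cdots$ under substitution. We write $N$ for the nerve.

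\begin{mainthm}\label{Result:FormalGroups}
For every ring $\kk$ and every $n=1,2,\dots,\infty$, we have a weak-equivalence
\begin{equation*}
\Map_{\Op_0}(\POp_n,\Lambda^{-1}\COp)\simeq N\G_{n-1}(\kk).
\end{equation*}
\end{mainthm}

Thus, for $n\geq 3$, homotopy classes of morphisms $\POp_n\rightarrow\Lambda^{-1}\COp$ are strict isomorphism classes of commutative formal group laws. The fundamental groups are the groups of strict automorphisms, and the higher homotopy groups vanish. The constant $c\in\kk$ of Fresse's theorem reappears as the law $x+y+cxy$. Over $\overline{\FF}_p$, the strict Morava stabilizer groups of all heights occur as fundamental groups.

The next statement covers the other values of $m$. We write $\Conf_s(\RR^n)$ for the space of unordered configurations of $s$ points, and $\sgn$ for the sign representation over $\kk$.

\begin{mainthm}\label{Result:AllSuspensions}
Let $\kk$ be any ring.
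\begin{enumerate}
\item For $m<0$, the space $X_{n,m}$ is contractible.
\item For $1\leq m\leq n$, there are maps
\begin{equation*}
N\G_{n-m}(\kk)\xrightarrow{\sigma}X_{n,m}\xrightarrow{\rho}N\G_{n-m}(\kk)
\end{equation*}
whose composite is homotopic to the identity.
\item For $m\geq n$, the space $X_{n,m}$ is connected, and for $i\geq 1$ we have
\begin{equation*}
\pi_i(X_{n,m})\cong\prod_{s\geq 2}H_{i-1+(n-m)(s-1)}(\Conf_s(\RR^n);\sgn^{n-m}).
\end{equation*}
\end{enumerate}
\end{mainthm}

Here and below, product formulas for $\pi_0$ and $\pi_1$ are bijections of sets.

It is natural to ask whether Theorem~\ref{Result:FormalGroups} persists for $m\geq 2$, or at least whether formal group laws still classify the components. We answer both questions.

\begin{mainthm}\label{Result:Sharpness}
Assume $2\leq m<n$.
\begin{enumerate}
\item The map $\rho$ is a weak-equivalence if and only if $m$ is odd and $\QQ\subset\kk$.
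\item Let $\kk$ be a field of characteristic $p>0$. Assume $m\geq 4$, or $p=2$ and $m\geq 3$. Then there is a morphism $\POp_\infty\rightarrow\Lambda^{-m}\COp$ which is not homotopic to the zero morphism, but becomes so after restriction to $\POp_{m+1}$. In particular, $\rho$ is not injective on $\pi_0(X_{\infty,m})$.
\end{enumerate}
\end{mainthm}

In characteristic zero, we complete the computation in the range left open by Theorem~\ref{Result:AllSuspensions}.

\begin{mainthm}\label{Result:Rational}
Assume $\QQ\subset\kk$ and $1\leq m<n$. If $m$ is odd, then $X_{n,m}$ is contractible. If $m$ is even, then, for every $i\geq 0$ and every base point, $\pi_i(X_{n,m})$ is a product of copies of $\kk$, one for each occurrence of $i$ in the following list:
\begin{itemize}
\item the single integer $m$, when $n=\infty$;
\item the integers $m-a(n-m)$, $a\geq 0$, when $n$ is even;
\item the integers $m+be$, $b\geq 0$, and $1+be$, $b\geq 1$, when $n$ is odd, where $e=2m-n-1$.
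\end{itemize}
\end{mainthm}

When $2\leq m<n$ and $\QQ\not\subset\kk$, we do not determine the set of components, and we compute the homotopy groups in general only at the zero morphism. A full computation would have to include the homotopy groups of spheres, as we deduce from Mandell's theorem~\cite{Mandell} in~\S\ref{Sharpness:Spheres}.

\medskip
The closest earlier results that we know are the following. Commutative formal groups give algebras with the cohomology of a circle through Cartier duality (see Moulinos--Robalo--To\"en~\cite{MRT} and Moulinos~\cite{Moulinos}). Mondal and Reinecke~\cite{MondalReinecke} work over a field, with derived commutative rings instead of $E_n$-algebras. They extract formal Lie groups from such rings, recovering those of Artin--Mazur~\cite{ArtinMazur}, and they classify certain of these rings by formal Lie groups. They also introduce formal spheres, and show that the unipotent homotopy type of a Calabi--Yau variety is determined by its formal group. Our maps $\rho$ and $\sigma$ are analogues of their constructions, for $E_n$-algebras over any ring. Theorem~\ref{Result:Sharpness}(b) shows that the formal group does not determine a general $E_\infty$-algebra with the same cohomology. In another setting, Schwede~\cite{Schwede} identifies strict isomorphism classes of formal group laws with homotopy classes of certain maps of ring spectra.

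Heuts and Land~\cite{HeutsLand} study one particular point of $X_{\infty,m}$, the cochain algebra of the sphere. They prove that it is trivial as an $E_m$-algebra, and that it is trivial as an $E_{m+1}$-algebra only over $\QQ$-algebras. We use their description of the right adjoint of the bar construction. For the rational homotopy of mapping spaces between the topological $E_n$-operads themselves, see~\cite{FTW}.

\medskip
In~\S\ref{Tower}, we apply Fresse's decomposition by arity to the spaces $X_{n,m}$. This gives assertions (a) and (c) of Theorem~\ref{Result:AllSuspensions}, and Theorem~\ref{Result:Rational}. The main step is taken in~\S\ref{Series}. We regard an $E_n$-algebra as an $E_{n-m}$-algebra in $E_m$-algebras, and we show that the endomorphism operad of the $E_m$-algebra $\kk\oplus\kk[-m]$ has the operad of formal power series as its set of components. Theorem~\ref{Result:Sharpness} is proved in~\S\ref{Sharpness}. The concluding section draws some consequences.

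\section*{Conventions and background}

We follow the conventions of~\cite{FresseMapping} for dg-modules and operads. Differentials lower degrees, and $\kk[d]$ is the free module of rank one in degree $d$. We have
\begin{equation*}
\Lambda^{-m}\COp(s) = \kk[m(s-1)]\otimes\sgn^m = \Hom(\kk[-m]^{\otimes s},\kk[-m]),\qquad s\geq 1.
\end{equation*}
The Lie operad is denoted by $\LOp$. The zero morphism $\POp_n\rightarrow\Lambda^{-m}\COp$ is the one which vanishes in all arities $s\geq 2$. We write $K_m$ for the module $\kk[-m]$ with the corresponding algebra structure.

Let $\D$ be the derived $\infty$-category of $\kk$. Let $\A_n$ be the $\infty$-category of augmented $E_n$-algebras in $\D$, for $0\leq n\leq\infty$, and write $\overline{A}$ for the augmentation ideal of $A\in\A_n$. For $n\geq 1$, the functor $A\mapsto\overline{A}$ identifies $\A_n$ with the $\infty$-category of non-unitary $E_n$-algebras~\cite[Proposition 5.4.4.10]{Lurie}. The latter is the localization of the category of $\POp_n$-algebras at the quasi-isomorphisms~\cite[Theorem 4.1.1]{Hinich}. For $n=0$, the same functor gives $\A_0\simeq\D$.

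We write $[A,B]$ for the set of homotopy classes of morphisms, and $(-)^{\simeq}$ for the maximal $\infty$-groupoid of an $\infty$-category.

\section{The arity tower and the zero morphism}\label{Tower}

The goal of this section is to collect what can be read from a quasi-free model of the source. We begin with the interpretation of our mapping spaces in terms of algebras.

For a cofibrant operad $\POp$ and a cofibrant dg-module $V$, the space of maps from $\POp$ to the endomorphism operad of $V$ is the homotopy fiber, over $V$, of the forgetful map between the classifying spaces of weak-equivalences of $\POp$-algebras and of dg-modules. This theorem is due to Rezk~\cite[Theorem 1.1.5]{Rezk} in the simplicial setting. It was extended to monoidal model categories by Muro~\cite{Muro} for non-symmetric operads and by Carmona~\cite{Carmona} for symmetric operads. In our notation, it gives:

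\begin{fact}\label{Tower:Structures}
The space $X_{n,m}$ is the homotopy fiber over $\kk[-m]$ of the map $\A_n^{\simeq}\rightarrow\D^{\simeq}$, $A\mapsto\overline{A}$. This identification is compatible with restriction in $n$.
\end{fact}

\subsubsection{Recollections on cofibrant $E_n$-operads}\label{Tower:Model}
We take for $\POp_n$ a cobar construction $\BOp^c(\DOp_n)$, where $\DOp_n$ is a cooperad which is cofibrant as a $\Sigma_*$-object.

For $n<\infty$, we take $\DOp_n = \Lambda^{-n}\EOp_n^{\vee}$, as allowed by~\cite[Theorem A]{FresseKoszul}. Here $\EOp_n(s)$ is a finite non-negatively graded complex of free $\kk[\Sigma_s]$-modules, equivalent to the chains on the ordered configuration space of $\RR^n$. In particular, $\DOp_n(s)$ lies in degrees $\leq n(s-1)$. For $n=\infty$, we take the bar construction of the Barratt--Eccles operad.

The homology of $\DOp_n(s)$ lies in the degrees $s-1+r(n-1)$, $r\geq 0$, when $n<\infty$, and in the single degree $s-1$ when $n=\infty$. For $n\geq 2$, we have
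\begin{equation*}
H_{s-1}(\DOp_n(s)) = \LOp(s)^{\vee}\otimes\sgn.
\end{equation*}
These assertions follow from Cohen's computations~\cite{Cohen} and, for $n=\infty$, from the Koszul property of $\COp$ over any ring~\cite{FressePartitions}.

\subsubsection{Recollections on derived indecomposables}\label{Tower:Indecomposables}
Let $A$ be a $\POp_n$-algebra which is cofibrant as a dg-module. The bar-cobar resolution of $A$ (see~\cite[\S 4]{FresseCylinder}) has the complex
\begin{equation*}
Q_n(A) = \Bigl(\bigoplus_{s\geq 1}(\DOp_n(s)\otimes A^{\otimes s})_{\Sigma_s},\partial\Bigr)
\end{equation*}
as its indecomposables. Hence $\Map(A,K_d)\simeq\Map_{\D}(Q_n(A),\kk[-d])$. The twisting differential $\partial$ lowers the arity $s$, so that $Q_n(A)$ has a natural filtration by arity.

For $A=K_{d'}$, we have $\partial=0$. A class $f\in[K_{d'},K_d]$ is therefore a sequence of components $f_s$, $s\geq 1$, and $f_1$ is the underlying map of dg-modules. Composition is given by the coproduct of $\DOp_n$: on representing cocycles, $(gf)_s$ is a sum of terms $g_r(f_{s_1},\dots,f_{s_r})$ with $s_1+\dots+s_r=s$.

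\subsubsection{The tower}\label{Tower:Definition}
The operad $\POp_n$ is quasi-free on the modules $M(s) = \kk[-1]\otimes\DOp_n(s)$, $s\geq 2$. Let $\sk_s\POp_n$ be the suboperad generated in arities $\leq s$. Put
\begin{equation*}
X^{(s)} = \Map_{\Op_0}(\sk_s\POp_n,\Lambda^{-m}\COp),\qquad
T_i^s = H_i\bigl(\Hom_{\Sigma_s}(M(s),\Lambda^{-m}\COp(s))\bigr),\quad i\in\ZZ.
\end{equation*}
By~\cite[\S 1]{FresseMapping}, $X_{n,m}$ is the limit of the tower of fibrations formed by the spaces $X^{(s)}$, and $X^{(1)}$ is a point. The operad $\sk_s\POp_n$ is obtained from $\sk_{s-1}\POp_n$ by attaching a cone along the free operad on $\kk[-1]\otimes M(s)$. We therefore have homotopy fiber sequences
\begin{equation*}
X^{(s)}\rightarrow X^{(s-1)}\rightarrow Y^{(s)},\qquad\pi_i(Y^{(s)}) = T_{i-1}^s.
\end{equation*}
Thus the obstruction to lifting a point of $X^{(s-1)}$ lies in $T_{-1}^s$, and a non-empty fiber of $X^{(s)}\rightarrow X^{(s-1)}$ has the homotopy groups $T_i^s$, $i\geq 0$. The zero morphism always lifts.

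\begin{lemm}\label{Tower:Groups}
Put $\tau = (m-1)(s-1)+1$.
\begin{enumerate}
\item We have $T_i^s=0$ for $i>\tau$.
\item For $0\leq r\leq n-2$, we have $T_{\tau-r}^s = H^r(\Sigma_s;\LOp(s)\otimes\sgn^{m-1})$.
\item For $n<\infty$, we have $T_i^s = H_{i-1+(n-m)(s-1)}(\Conf_s(\RR^n);\sgn^{n-m})$.
\end{enumerate}
\end{lemm}

\begin{proof}
The complex $M(s)$ is cofibrant over $\kk[\Sigma_s]$, so $T_*^s$ is a hyper-Ext group. The homology of $M(s)$ starts in degree $s-2$, and the target lies in degree $m(s-1) = \tau+s-2$. This gives (a). For $n\geq 2$, the bottom homology of $M(s)$ is the free $\kk$-module $\LOp(s)^{\vee}\otimes\sgn$, and the next homology group lies $n-1$ degrees higher. This gives (b).

For $n<\infty$, the complex which defines $T_*^s$ is $(\EOp_n(s)\otimes\sgn^{n-m})^{\Sigma_s}$, with degrees raised by $1-(n-m)(s-1)$. Invariants and coinvariants agree because the action is free, and (c) follows.
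\end{proof}

\begin{prop}\label{Tower:Zero}
For all $n$ and $m$, the homotopy groups at the zero morphism are
\begin{equation*}
\pi_i(X_{n,m},0)\cong\prod_{s\geq 2}T_i^s,\qquad i\geq 1.
\end{equation*}
If $T_0^s=0$ for all $s\geq 2$, then $X_{n,m}$ is connected.
\end{prop}

\begin{proof}
By Fact~\ref{Tower:Structures}, the loop space of $X_{n,m}$ at zero is the fiber over the identity of the map $\Map(K_m,K_m)\rightarrow\Map_{\D}(\kk[-m],\kk[-m])$. By~\S\ref{Tower:Indecomposables}, this map is the projection of the product
\begin{equation*}
\prod_{s\geq 1}\Map_{\D}\bigl((\DOp_n(s)\otimes\kk[-m]^{\otimes s})_{\Sigma_s},\kk[-m]\bigr)
\end{equation*}
onto its first factor. For $s\geq 2$, the group $\pi_{i-1}$ of the $s$th factor is $T_i^s$. This proves the formula.

Suppose that all $T_0^s$ vanish. If $X^{(s-1)}$ is connected, then all fibers of $X^{(s)}\rightarrow X^{(s-1)}$ are equivalent to the fiber over zero, which is non-empty and connected. By induction, we have a tower of connected spaces whose maps are surjective on fundamental groups. Its limit is connected.
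\end{proof}

\subsubsection{Proof of assertions (a) and (c) of Theorem~\ref{Result:AllSuspensions}}
If $m<0$, then $\tau<0$ for all $s\geq 2$, so that $T_i^s=0$ for all $i\geq 0$. If $m\geq n$, then Lemma~\ref{Tower:Groups}(c) identifies $T_0^s$ with a homology group of negative degree, which vanishes. In both cases, Proposition~\ref{Tower:Zero} gives the conclusion.\qed

\subsubsection{Proof of Theorem~\ref{Result:Rational}}
Take $n=\infty$ first. By Lemma~\ref{Tower:Groups}, $T_i^s$ vanishes for $i\neq\tau$, and $T_\tau^s$ is the part of arity $s$ of the free graded Lie algebra on a generator of degree $m-1$. The only non-zero group is therefore $T_m^2=\kk$, for $m$ even. We apply Proposition~\ref{Tower:Zero}.

Now let $n<\infty$ and put $j=n-m\geq 1$. By Lemma~\ref{Tower:Groups}(c) and~\cite{Cohen}, $T_i^s$ is the part of arity $s$ and degree $i-1-j$ of the free $n$-Gerstenhaber algebra on a generator $y$ of degree $-j$. This algebra is free graded commutative on $y$ if $m$ is odd. If $m$ is even, it is free graded commutative on $y$ and on $w=[y,y]$, which has arity $2$ and degree $m-1-j$.

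If $m$ is odd, then the only monomials of arity $\geq 2$ are the powers $y^a$, for $j$ even. They give $i=1-(a-1)j<0$, so that $X_{n,m}$ is contractible. If $m$ is even, then the monomials of arity $\geq 2$ and the corresponding values of $i$ are:
\begin{equation*}
\begin{array}{lll}
n\text{ even:} & y^a\ (a\geq 2),\quad i=1-(a-1)j; & y^aw\ (a\geq 0),\quad i=m-aj;\\[2pt]
n\text{ odd:} & yw^b\ (b\geq 1),\quad i=1+be; & w^{b+1}\ (b\geq 0),\quad i=m+be.
\end{array}
\end{equation*}
The non-negative values are those listed in the theorem. If $n$ is odd and $e\geq 0$, then all values are positive, and Proposition~\ref{Tower:Zero} concludes.

In the remaining cases, only finitely many monomials have $i\geq -1$. Those with $i\geq 0$ have pairwise distinct even values of $i$. The value $i=-1$ occurs only for $y^2$ when $j=2$, and for $yw$ when $e=-2$. These monomials have arity $s=2$ and $s=3$ respectively. For these $s$, the space $X^{(s-1)}$ is connected, because $T_0^2=0$, and so the obstruction vanishes as it does for the zero morphism.

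Hence all fibers in the tower are non-empty, and they are contractible for $s$ large. By induction on $s$, the odd homotopy groups of $X^{(s)}$ vanish at every base point, and the connecting maps of the homotopy exact sequences are trivial by parity. Each even degree receives at most one contribution $\kk$. The theorem follows.\qed

\section[Power series and formal group laws]{The operad of power series\\and formal group laws}\label{Series}

In this section, we prove Theorem~\ref{Result:FormalGroups} and assertion (b) of Theorem~\ref{Result:AllSuspensions}. The tensor product of algebras makes each $\A_m$ a symmetric monoidal $\infty$-category. Its unit $\kk$ is a zero object, so that we have projections $p_i:B^{\otimes r}\rightarrow B$ for every $B\in\A_m$. We use two known results.

\begin{fact}[{Dunn additivity, see~\cite[Theorem 5.1.2.2]{Lurie}}]\label{Series:Additivity}
We have $\A_{m+j}\simeq\Alg_{E_j}(\A_m)$ for $0\leq m<\infty$ and $0\leq j\leq\infty$.
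\end{fact}

\begin{fact}[{see~\cite[\S 5.2.3]{Lurie} and~\cite[Theorem 2.4 and Corollary 2.7]{HeutsLand}}]\label{Series:Bar}
The functor $\Br:\A_{m+1}\rightarrow\A_m$, $B\mapsto\kk\otimes_B\kk$, is symmetric monoidal. It has a right adjoint $\omega$, and the augmentation ideal of $\omega A$ is $\kk[-1]\otimes\overline{A}$.
\end{fact}

As the right adjoint of a symmetric monoidal functor, $\omega$ is lax symmetric monoidal. We put $S_0=\kk\oplus\kk\in\A_0$ and $S_m=\omega^mS_0\in\A_m$. The augmentation ideal of $S_m$ is $\kk[-m]$. For $m\geq 1$, the space $X_{m,m}$ is connected by Theorem~\ref{Result:AllSuspensions}(c). Consequently, \emph{every object of $\A_m$ with augmentation ideal $\kk[-m]$ is equivalent to $S_m$}. From now on, we assume $m\geq 1$.

\subsubsection{The ring of functions of an algebra}\label{Series:Functions}
Let $B\in\A_m$. We represent $\Br^{m-1}B\in\A_1$ by an augmented associative dg-algebra whose augmentation ideal is a cofibrant dg-module. Then $\Br^mB$ is represented by the usual bar complex of this algebra, which is a dg-coalgebra under deconcatenation. Thus
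\begin{equation*}
\Phi(B) = H_0(\Hom(\Br^mB,\kk))
\end{equation*}
is an augmented $\kk$-algebra, and $\Phi$ is a contravariant functor on the homotopy category of $\A_m$. By adjunction, we have
\begin{equation}\label{Adjunction}
\pi_i(\Map_{\A_m}(B,S_m)) = H_i(\Hom(\overline{\Br^mB},\kk)),\qquad i\geq 0.
\end{equation}
In particular, $[B,S_m]$ is the augmentation ideal of $\Phi(B)$. Let $t\in\Phi(S_m)$ be the element given by the identity of $S_m$. By naturality, a morphism $f:B\rightarrow S_m$ corresponds to $\Phi(f)(t)$. The projections of $S_m^{\otimes r}$ give elements $t_i=\Phi(p_i)(t)$.

\begin{lemm}\label{Series:Computation}\hspace*{0pt}
\begin{enumerate}
\item We have $\Phi(S_m^{\otimes r}) = \kk[[t_1,\dots,t_r]]$.
\item An endomorphism of $S_m$ acts on $H_{-m}(S_m)=\kk$ by the linear coefficient of the corresponding series in $t$.
\item The spaces $\Map_{\A_1}(S_1^{\otimes r},S_1)$ are homotopically discrete.
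\end{enumerate}
\end{lemm}

\begin{proof}
We may represent $S_m$ by the commutative dg-algebra $\kk\oplus\kk[-m]$ with square zero ideal. On commutative dg-algebras which are cofibrant as dg-modules, the functor $\Br$ is computed by the bar complex with its shuffle product (see~\cite{FresseBar}). So $\Br^{m-1}S_m$ is represented by the classical $(m-1)$-fold bar complex $C$ of this algebra.

By induction on $i<m$, the augmentation ideal of the $i$-fold bar complex lies in degrees $\leq i-m$, and is spanned in degree $i-m$ by the $i$-fold suspension of the generator. Indeed, a word of length $\ell$ has degree at most $\ell(i-m)$. Hence $\overline{C}$ lies in degrees $\leq -1$ and is spanned in degree $-1$ by a single cycle $u$. We have $u^2=0$. This is clear for $m=1$. For $m>1$, the element $u$ is a word of length one and of odd degree, so that the two terms of its shuffle square cancel.

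It follows that $\Br C$ lies in degrees $\leq 0$. Its part $\Gamma$ of degree $0$ has the words $[u|\cdots|u]$ as a basis, and the differential vanishes on $\Gamma$. Thus $\Gamma$ is a subcoalgebra of $\Br C$ and a direct summand of it as a complex. The dual algebra of $\Gamma$ is $\kk[[z]]$, with $z$ dual to $[u]$.

By Fact~\ref{Series:Bar}, we have $\Br^{m-1}(S_m^{\otimes r})\simeq C^{\otimes r}$. The shuffle map $(\Br C)^{\otimes r}\rightarrow\Br(C^{\otimes r})$ is a natural homotopy equivalence and a morphism of dg-coalgebras (see~\cite{EilenbergMoore}). We conclude that
\begin{equation*}
\Phi(S_m^{\otimes r}) = \Hom(\Gamma^{\otimes r},\kk) = \kk[[z_1,\dots,z_r]],\qquad z_i=\Phi(p_i)(z).
\end{equation*}
For $m=1$, we have $\Br C=\Gamma$, and (c) follows from~(\ref{Adjunction}).

The linear coefficient of a series in $z$ is its value on $[u]$. This word is the image of the generator under the natural map $\kk[m]\otimes\overline{S}_m\rightarrow\Br^mS_m$. Write $t=\alpha z+\cdots$. If an endomorphism $g$ of $S_m$ acts on $H_{-m}(S_m)$ by $\lambda$, then we obtain
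\begin{equation*}
\Phi(g)(t) = \lambda\alpha z+\cdots.
\end{equation*}
Every element of the augmentation ideal has the form $\Phi(g)(t)$, and in particular $z$ does. Hence $\alpha$ is invertible, and (b) follows.

Finally, a morphism of augmented algebras between power series rings in finitely many variables preserves the powers of the augmentation ideals. It is therefore the substitution of its values on the variables. Applied to $\Phi(p_i)$, this gives $t_i=t(z_i)$. Since $\alpha$ is invertible, the elements $t_i$ form a system of coordinates, which proves (a).
\end{proof}

\subsubsection{The operad of power series}
Let $\Ser(r)$ be the set of series in $\kk[[t_1,\dots,t_r]]$ with zero constant term, for $r\geq 0$. These sets form an operad under substitution in disjoint sets of variables. Note that $\Ser(0)=\{0\}$.

Let $\Sc_m$ be the full suboperad of the symmetric monoidal $\infty$-category $\A_m$ on the objects equivalent to $S_m$. Its spaces of operations are the spaces $\Map_{\A_m}(S_m^{\otimes r},S_m)$. Let $h\Sc_m$ be the operad in sets obtained by passing to components. The lax symmetric monoidal functor $\omega^{m-1}$ restricts to a morphism of $\infty$-operads $\Sc_1\rightarrow\Sc_m$.

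\begin{prop}\label{Series:Operad}
Lemma~\ref{Series:Computation} gives an equivalence of operads $h\Sc_m\simeq\Ser$. The composite
\begin{equation*}
\Sc_1\xrightarrow{\omega^{m-1}}\Sc_m\rightarrow h\Sc_m\simeq\Ser
\end{equation*}
is an equivalence of $\infty$-operads.
\end{prop}

\begin{proof}
We have $[S_m^{\otimes r},S_m]=\Ser(r)$, and the symmetric group acts by permuting the $t_i$. The operadic composite of $f$ with $g_1,\dots,g_r$ is $\Phi(g)(f)$, where $g=g_1\otimes\dots\otimes g_r$. The morphism $p_ig$ is the projection onto the $i$th block of factors, followed by $g_i$. Hence $\Phi(g)$ sends $t_i$ to the series $g_i$ in the $i$th block of variables. As we observed at the end of the last proof, $\Phi(g)$ is then the corresponding substitution. This proves the first assertion.

Let $\epsilon:C=\Br^{m-1}S_m\rightarrow S_1$ be the counit of the adjunction. The map
\begin{equation*}
[S_1^{\otimes r},S_1]\rightarrow[S_m^{\otimes r},S_m] = [C^{\otimes r},S_1]
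\end{equation*}
induced by $\omega^{m-1}$ is composition with $\epsilon^{\otimes r}$. It is thus the restriction of a morphism of augmented algebras $\Phi(S_1^{\otimes r})\rightarrow\Phi(S_m^{\otimes r})$. We have $p_i\epsilon^{\otimes r}=\epsilon p_i$, and $\epsilon$ is adjoint to the identity of $S_m$. So this morphism sends $t_i$ to $t_i$, and it is the identity on $\Ser(r)$. The spaces of operations of $\Sc_1$ are discrete by Lemma~\ref{Series:Computation}(c), and the second assertion follows.
\end{proof}

\subsubsection{Proof of Theorem~\ref{Result:FormalGroups} and of assertion (b) of Theorem~\ref{Result:AllSuspensions}}\label{Series:Proof}
Put $j=n-m$. By Fact~\ref{Series:Additivity} and the uniqueness of $S_m$, the $\infty$-category $\Alg_{E_j}(\Sc_m)$ is the full subcategory of $\A_n$ on the algebras with augmentation ideal equivalent to $\kk[-m]$. The automorphism space of $\kk[-m]$ is the discrete group $\kk^{\times}$. By Fact~\ref{Tower:Structures}, $X_{n,m}$ is therefore the homotopy fiber of a map
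\begin{equation*}
\Alg_{E_j}(\Sc_m)^{\simeq}\rightarrow\Sc_m^{\simeq}\rightarrow B\kk^{\times},
\end{equation*}
where $\Sc_m^{\simeq}$ is the classifying space of the automorphisms of $S_m$. The second arrow factors through $h\Sc_m^{\simeq}$, because $B\kk^{\times}$ is a $1$-type. By Lemma~\ref{Series:Computation}(b), it is induced by the linear coefficient.

Proposition~\ref{Series:Operad} now gives maps over $B\kk^{\times}$
\begin{equation}\label{Retraction}
\Alg_{E_j}(\Sc_1)^{\simeq}\rightarrow\Alg_{E_j}(\Sc_m)^{\simeq}\rightarrow\Alg_{E_j}(\Ser)^{\simeq}
\end{equation}
whose composite is an equivalence. For $m=1$, the first map is the identity.

Since $\Ser$ is an operad in sets, an $E_j$-algebra in $\Ser$ is an algebra over the operad of components of $E_j$. For $j=0$, there is only one. For $j=1$, it is an associative operation $F\in\Ser(2)$ with unit $0\in\Ser(0)$, that is, a formal group law. For $j\geq 2$, it is a commutative law. A morphism of algebras is a series $f\in\Ser(1)$, subject for $j\geq 1$ to the relation $f(F(x,y))=F'(f(x),f(y))$.

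Every unit of $\kk$ is the linear coefficient of an isomorphism with given source, namely a rescaling. So the homotopy fiber of $\Alg_{E_j}(\Ser)^{\simeq}\rightarrow B\kk^{\times}$ is the nerve of the groupoid of strict isomorphisms $\G_j(\kk)$. We take homotopy fibers in~(\ref{Retraction}) to obtain $\sigma$ and $\rho$. For $m=1$, the map $\rho$ is an equivalence.\qed

\medskip
By construction, $\rho$ commutes with the restriction maps $X_{n,m}\rightarrow X_{n',m}$ for $m\leq n'\leq n$.

\section{What formal group laws do not detect}\label{Sharpness}

The goal of this section is to prove Theorem~\ref{Result:Sharpness}.

\subsubsection{Proof of assertion (a)}
If $m$ is odd and $\QQ\subset\kk$, then $X_{n,m}$ is contractible by Theorem~\ref{Result:Rational}, and so is its retract. In the other cases, we exhibit a non-zero group $T_i^s$ with $i\geq 2$. By Proposition~\ref{Tower:Zero}, the space $X_{n,m}$ is then not equivalent to the nerve of a groupoid.

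For $m$ even, Lemma~\ref{Tower:Groups}(b) gives $T_m^2=\kk$. For $m$ odd, choose a prime $p$ which is not invertible in $\kk$. Since $n\geq 3$, the same lemma gives
\begin{equation*}
T_{(m-1)(p-1)}^p = H^1(\Sigma_p;\LOp(p)),\qquad (m-1)(p-1)\geq 2.
\end{equation*}
Let $L$ be the component of arity $p$ of the Lie operad over $\ZZ$. We have $L^{\Sigma_p}=0$, because the free Lie algebra on one generator over $\QQ$ is abelian. On the other hand, the sum of the $p!$ multilinear words in $p$ letters is a Lie polynomial modulo $p$, by Jacobson's formula, so that $(L/pL)^{\Sigma_p}\neq 0$. The Bockstein sequence shows that the finite group $H^1(\Sigma_p;L)$ has $p$-torsion. Hence $H^1(\Sigma_p;L)\otimes\kk$ maps onto $\kk/p\kk\neq 0$. This tensor product embeds in $H^1(\Sigma_p;\LOp(p))$ by the universal coefficient theorem.\qed

\medskip
For assertion (b), we work with non-unitary $E_\infty$-algebras over a field of characteristic $p$. The algebras $K_d$ represent topological Andr\'e--Quillen cohomology, and we have $\Omega K_d=K_{d+1}$. Over $\FF_p$, the morphisms between them are known.

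\begin{fact}[{see~\cite[Theorems 1.1 and 1.2]{Zhang}}]\label{Sharpness:Operations}
There are morphisms, concentrated in arity $p$ and compatible with $\Omega$ up to sign,
\begin{align*}
R^i & :K_d\rightarrow K_{d-i} && (p=2,\ i>-d),\\
\beta^{\varepsilon}R^i & :K_d\rightarrow K_{d-2(p-1)i-\varepsilon} && (p\text{ odd},\ 2i>-d,\ \varepsilon=0,1).
\end{align*}
Call a composite $\beta^{\varepsilon_1}R^{i_1}\cdots\beta^{\varepsilon_l}R^{i_l}$ on $K_d$ admissible if $i_\nu\geq pi_{\nu+1}+\varepsilon_{\nu+1}$ for all $\nu<l$. For $p=2$, we take all $\varepsilon_\nu=0$ and also require $i_l>1-d$. The admissible composites are linearly independent. The Adem relations include the following ones, valid whenever all terms are defined:
\begin{align*}
R^{-1}R^0 & = 0,\\
R^0R^2 & = R^2R^0+R^3R^{-1} && (p=2),\\
R^0\beta R^1 & = \beta R^1R^0+\sum_{0<c<p}\bigl(\lambda_c\,\beta R^{1+c}R^{-c}+\mu_c\,R^{1+c}\beta R^{-c}\bigr) && (p\text{ odd}),
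\end{align*}
for certain $\lambda_c,\mu_c\in\FF_p$.
\end{fact}

\subsubsection{Two operations}\label{Sharpness:TwoOperations}
Let $m$ be as in Theorem~\ref{Result:Sharpness}(b). Put $d=m+1$ if $p=2$, and $d=m+2(p-1)$ if $p$ is odd. Consider
\begin{equation*}
K_d\xrightarrow{a}K_{m-1}\xrightarrow{b}K_{d-1},
\end{equation*}
where $a=R^0R^2$ if $p=2$, $a=R^0\beta R^1$ if $p$ is odd, and $b=R^{-1}$. The bound on $m$ is exactly the condition for $b$ to be defined. The morphisms $a$ and $b$ are concentrated in arities $p^2$ and $p$ respectively. We have
\begin{equation}\label{TwoComposites}
b\circ a=0\qquad\text{and}\qquad a\circ\Omega b\neq 0.
\end{equation}
The first identity follows from $R^{-1}R^0=0$. For the second, we expand $a$ by the Adem relation and append $\Omega b=\pm R^{-1}$. The result is a combination of distinct admissible composites on $K_m$, in which $R^2R^0R^{-1}$, respectively $\beta R^1R^0R^{-1}$, has a non-zero coefficient. Both properties are preserved by extension of scalars from $\FF_p$ to $\kk$.

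\subsubsection{The construction of an algebra}\label{Sharpness:Construction}
We first work with algebras equipped with an additional grading by weight, and we write $K_d\langle w\rangle$ for $K_d$ placed in weight $w$. By~\S\ref{Tower:Indecomposables}, homotopy classes of morphisms $K_{d'}\langle w\rangle\rightarrow K_d\langle sw\rangle$ form the component of arity $s$ of $[K_{d'},K_d]$. So $a$ and $b$ define morphisms
\begin{equation*}
K_d\langle 1\rangle\rightarrow K_{m-1}\langle p^2\rangle\rightarrow K_{d-1}\langle p^3\rangle
\end{equation*}
whose composite is null. Let $E$ be the homotopy fiber of the first one. We have a fiber sequence
\begin{equation*}
K_m\langle p^2\rangle\xrightarrow{\iota}E\xrightarrow{\pi}K_d\langle 1\rangle.
\end{equation*}
The homology of $E$ is the sum of $\kk[-d]$, in weight $1$, and of $\kk[-m]$, in weight $p^2$. A null-homotopy of $b\circ a$ gives a morphism
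\begin{equation*}
\tilde{b}:E\rightarrow\Omega K_{d-1}\langle p^3\rangle = K_d\langle p^3\rangle\qquad\text{with}\quad\tilde{b}\iota=\pm\Omega b.
\end{equation*}
It vanishes in homology for weight reasons.

We now forget the weights, form the difference $\pi-\tilde{b}$ in the abelian group $[E,K_d]$, and define $A$ by the fiber sequence
\begin{equation*}
A\xrightarrow{\kappa}E\xrightarrow{\pi-\tilde{b}}K_d.
\end{equation*}
The second map is an isomorphism on $H_{-d}$. Hence $A$ has the homology $\kk[-m]$, and $\kappa$ is an isomorphism on $H_{-m}$.

\begin{lemm}\label{Sharpness:LeadingTerm}
For every morphism $f:K_m\rightarrow E$, the components of $\tilde{b}f$ vanish in arities $<p$. The component of arity $p$ depends only on the map induced by $f$ in homology.
\end{lemm}

\begin{proof}
The class $\tilde{b}$ is given by a map on the summand of weight $p^3$ of $Q_\infty(E)$. Let $Q^{<p}\subset Q_\infty(E)$ be the subcomplex of arities $<p$. The homology of $E^{\otimes s}$ lies in weights $\leq sp^2$, so that $Q^{<p}$ is acyclic in weight $p^3$. Therefore $\tilde{b}$ comes from a class $\gamma$ on the quotient $Q_\infty(E)/Q^{<p}$.

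The filtration by arity is natural and homotopy invariant, and it splits for $K_m$. Hence $\tilde{b}f$ has no component of arity $<p$. Its component of arity $p$ is the pullback of $\gamma$ along the map
\begin{equation*}
(\DOp_\infty(p)\otimes\kk[-m]^{\otimes p})_{\Sigma_p}\rightarrow(\DOp_\infty(p)\otimes E^{\otimes p})_{\Sigma_p}
\end{equation*}
induced by $f$. The homotopy class of this map depends only on that of the map of dg-modules underlying $f$, which is determined by its effect in homology.
\end{proof}

\begin{lemm}\label{Sharpness:Exotic}
The algebra $A$ is equivalent to $K_m$ as an $E_{m+1}$-algebra, but not as an $E_\infty$-algebra.
\end{lemm}

\begin{proof}
The summand of arity $s$ of $Q_{m+1}(K_d)$ lies in degrees at most
\begin{equation*}
(m+1)(s-1)-ds\leq -m-1.
\end{equation*}
Hence every morphism of $E_{m+1}$-algebras $K_d\rightarrow K_{m-1}$ is null. This applies to $a$, so that $E\simeq K_d\times K_m$ as an $E_{m+1}$-algebra. The composite of $\kappa$ with the second projection is an isomorphism in homology. This proves the first assertion.

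Suppose that $A\simeq K_m$ as an $E_\infty$-algebra. After rescaling this equivalence, we may regard $\kappa$ as a morphism $K_m\rightarrow E$ which agrees with $\iota$ in homology. Put $g=\pi\kappa=\tilde{b}\kappa$. Since $a\pi=0$, we have $ag=0$.

By Lemma~\ref{Sharpness:LeadingTerm}, the components of $g$ vanish in arities $<p$, and $g_p=(\tilde{b}\iota)_p=\pm\Omega b$. We represent $g$ by a cocycle which vanishes in arities $<p$, and we apply the composition formula of~\S\ref{Tower:Indecomposables}. Since $a$ is concentrated in arity $p^2$, only $g_p$ contributes to the component of arity $p^3$ of $ag$. This component is therefore $\pm a\circ\Omega b$, which is non-zero by~(\ref{TwoComposites}). We have reached a contradiction.
\end{proof}

\subsubsection{Proof of assertion (b)}
By Fact~\ref{Tower:Structures}, a generator of $H_{-m}(A)$ makes $A$ a point of $X_{\infty,m}$. Every unit of $\kk$ acts on $K_m$ by an automorphism. So a point of $X_{n,m}$ lies in the component of zero if and only if the corresponding algebra is equivalent to $K_m$. Lemma~\ref{Sharpness:Exotic} then gives the first claim.

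The map $\rho$ commutes with restriction to $\POp_{m+1}$, and $\G_\infty(\kk)$ is a full subgroupoid of $\G_1(\kk)$. Hence $A$ and the zero morphism have strictly isomorphic formal group laws. This completes the proof of Theorem~\ref{Result:Sharpness}.\qed

\subsubsection{The homotopy groups of spheres}\label{Sharpness:Spheres}
Take $\kk=\overline{\FF}_p$ and $m\geq 2$. Let $\phi\in X_{\infty,m}$ be the point defined by the cochain algebra $B=C^*(\mathbb{S}^m;\kk)$ of the pointed $m$-sphere. By Mandell's theorem~\cite{Mandell}, the space of $E_\infty$-maps $B\rightarrow\kk$ is the $p$-completion of $\mathbb{S}^m$. Since $B$ is the cotensor of $\kk$ with $\mathbb{S}^m$, the space of augmented endomorphisms of $B$ is the $m$-fold loop space of this completion. Fact~\ref{Tower:Structures} now gives
\begin{equation*}
\pi_i(X_{\infty,m},\phi)\cong\pi_{m+i-1}(\mathbb{S}^m)\otimes\ZZ_p,\qquad i\geq 2.
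\end{equation*}

\section*{Applications}

We first locate Fresse's components among ours. Let $j\geq 1$. The component of $X_{j,0}$ indexed by $c\in\kk$ is the algebra $S_0=\kk\oplus\kk\xi$ with $\xi^2=c\xi$. The lax symmetric monoidal functor $\omega^m$ carries it to an $E_j$-algebra structure on $S_m$, and hence to a point of $X_{m+j,m}$. The product of this structure is adjoint to the composite
\begin{equation*}
\Br^mS_m\otimes\Br^mS_m\rightarrow S_0\otimes S_0\rightarrow S_0.
\end{equation*}
The counit $\Br^mS_m\rightarrow S_0$ has the coordinates $(1,t)$ in the basis $(1,\xi)$. The coefficient of $\xi$ in the composite is therefore $t\otimes 1+1\otimes t+c\,t\otimes t$. So $\rho$ sends this point to the law $x+y+cxy$.

These laws have height $1$ or $\infty$ over a field of characteristic $p$. The other heights give:

\begin{maincor}
If $\QQ\not\subset\kk$, then $X_{n,m}$ has infinitely many components for $1\leq m<n$. For such a ring, $X_{n,m}$ is connected if and only if $m<0$ or $m\geq n$.
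\end{maincor}

\begin{proof}
Let $p$ be a prime which is not invertible in $\kk$. For each $h\geq 1$, the series $\sum_{i\geq 0}x^{p^{hi}}/p^i$ is the logarithm of a commutative formal group law over $\ZZ$, whose reduction modulo $p$ has height $h$ (see~\cite{Hazewinkel}). These laws remain pairwise non-isomorphic over the non-zero ring $\kk/p\kk$. We apply Theorem~\ref{Result:AllSuspensions}, together with Fresse's theorem for $m=0$.
\end{proof}

Now let $\kk$ be an algebraically closed field of characteristic $p$, and let $n\geq 2$. Theorem~\ref{Result:FormalGroups} turns the classification of Lazard, Dieudonn\'e and Lubin (see~\cite{Hazewinkel}) into a complete description of $\Map_{\Op_0}(\POp_n,\Lambda^{-1}\COp)$. All components are aspherical. One of them is given by the additive law, and its fundamental group consists of the series $x+\sum_{i\geq 1}a_ix^{p^i}$. The others are indexed by the pairs $(h,v)$, with $h\geq 1$ and $v\in\kk^{\times}$, where $vx^{p^h}$ is the leading term of the $p$-series. The fundamental group of such a component is the strict Morava stabilizer group of height $h$.

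Finally, for any ring, Theorem~\ref{Result:FormalGroups} settles the extension problem for morphisms with target $\Lambda^{-1}\COp$. A morphism on $\POp_2$ extends to $\POp_3$ if and only if its formal group law is commutative. In that case, it extends to $\POp_\infty$, and the space of extensions is contractible. The condition is not automatic: the law $x+y+\varepsilon xy^p$ over $\FF_p[\varepsilon]/(\varepsilon^2)$ gives a morphism $\POp_2\rightarrow\Lambda^{-1}\COp$ which does not extend.

\end{document}
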